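\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HQ}{\mathbb H}
\newcommand{\HH}[1]{\HQ\mathcal H^{#1}}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\iip}[1]{\langle\!\langle#1\rangle\!\rangle}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Deformations of quaternion K\"ahler spaces]
{Complete deformations of homogeneous quaternion K\"ahler spaces as quotients}
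\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
LeBrun proved that quaternionic hyperbolic space has an infinite dimensional
family of complete quaternion K\"ahler deformations. We prove the same for
every homogeneous quaternion K\"ahler manifold of negative scalar curvature,
including the exceptional symmetric spaces. We also show that all such
manifolds of a given dimension are joined to one another by paths of complete
quaternion K\"ahler metrics. The deformations are explicit quaternion K\"ahler
quotients of ball bundles.
\end{abstract}
\maketitle

\section*{Introduction}

The homogeneous quaternion K\"ahler manifolds of negative scalar curvature are
classified. By work of C.~B\"ohm and R.~Lafuente \cite{BL} they are the spaces
found by D.~Alekseevsky \cite{Al}, whose list was completed in \cite{dWVP,Co}.
They comprise the noncompact duals of the Wolf spaces and infinitely many
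non-symmetric spaces, and each is diffeomorphic to $\R^{4n}$. Compact quotients
of the symmetric ones are rigid \cite{Ho}. We are concerned here with
deformations of the simply connected spaces through complete metrics.

In 1991 C.~LeBrun \cite{Le} showed that quaternionic hyperbolic space $\HH n$
has infinitely many independent deformations of this kind. O.~Biquard
\cite{Bi1} later described them by their quaternionic contact structures at
infinity. Both arguments use the smooth boundary of the ball, which has no
counterpart in higher rank. In dimension four, where the rank is always one,
the complex hyperbolic plane also has an infinite dimensional family of
deformations \cite{Bi2,CS}, and H.~Pedersen's metrics \cite{Pe} join it to
$\HH1$.

Much less is known for the other spaces. V.~Cort\'es, M.~Dyckmanns and S.~Suhr
\cite{CDS} proved that the one-loop deformation of the c-map gives each of them
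a one parameter family of complete deformations (see also \cite{CRT}). Those
spaces which are built from a cubic form have further deformations, obtained by
varying the cubic \cite{CHM,Li}, but these are finite dimensional. For the
Hermitian series $SU(2,n)/S(U(2)\times U(n))$, the completeness criterion of
\cite{CDS} also allows one to perturb the prepotential. To our knowledge two
questions have remained open. Does LeBrun's theorem hold for every homogeneous
space, for instance for $SO_0(4,n)/SO(4)\times SO(n)$ and the exceptional
spaces? Can the spaces of higher rank be deformed to $\HH n$?

We answer both questions affirmatively, using an idea from the study of toric
self-dual Einstein metrics by C.~Boyer, D.~Calderbank, K.~Galicki and
P.~Piccinni \cite{BCGP}. They reduce the quaternionic ball, in the sense of
Galicki and Lawson \cite{GL}, by abelian groups which need not be compact. The
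quotient inherits completeness from the ball, and each coordinate of the ball
contributes one pole to the function which determines the metric. We apply
this to a bundle of balls over a given complete manifold $M$. The effect is to
add poles to the metric of $M$, with the following results.
\begin{enumerate}
\item Suitable positive measures on an abelian algebra of Killing fields
determine complete quaternion K\"ahler metrics on open subsets of $M$
(Theorem~\ref{main}).
\item For a symmetric space we obtain deformations parameterized by measures on
an interval, with at most countably many in each isometry class
(Theorem~\ref{sym}).
\item For every homogeneous space other than $\HH n$, and every $N$, we obtain
an $N$ parameter family of deformations whose isometry classes have dimension
bounded independently of $N$ (Theorem~\ref{alek}).
\item All the homogeneous spaces of dimension $4n$ are joined to $\HH n$ by
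paths of complete metrics (Theorem~\ref{path} and Corollary~\ref{conn}).
\end{enumerate}

Several ingredients are due to others. The ball bundle is a case of A.~Swann's
quaternionic join \cite{Sw1}. Reducing a product with $\HQ$ is the hyperk\"ahler
modification of Dancer and Swann \cite{DS,Sw2}. A single pole should be
compared with the parameter in the hyperk\"ahler/quaternion K\"ahler
correspondence \cite{Ha,Hi,ACM,Fo}. Several poles over a point give Galicki's
multi-centre metrics \cite{Ga}, and continuous distributions of poles were used
in dimension four by Calderbank and Singer \cite{CS}. Our contribution is the
superposition of poles over an arbitrary base, its completeness, and the proof
that the resulting metrics are essentially distinct. The construction needs
Killing fields, and says nothing about manifolds of finite volume.

\section{Quaternion K\"ahler Connections}

All quaternion K\"ahler metrics in dimension $4n$ are scaled to have scalar
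curvature $-16n(n+2)$. For $n=1$ the term means self-dual Einstein. We write
$\cV$ for the quaternionic bundle, and $a\cdot b$ for the Euclidean product on
$\Imag\HQ$.

An oriented orthonormal frame identifies $\cV$ with $\Imag\HQ$. It makes each
tangent space a right quaternionic vector space, with a Hermitian form
$\ip{X,Y}$ which is linear in $Y$ and has real part $g$. The Levi-Civita
connection on $\cV$ is $D\mu=d\mu+[\alpha,\mu]$ for an $\Imag\HQ$-valued
$1$-form $\alpha$, and
\begin{equation}\label{curv}
(d\alpha+\alpha\wedge\alpha)(X,Y)=-2\Imag\ip{X,Y}.
\end{equation}
The three $2$-forms on the right determine the quaternionic structure and the
metric algebraically. Thus $g$ depends smoothly on the $1$-jet of $\alpha$. The
converse of \eqref{curv} is well known.

\begin{proposition}\label{crit}
Let $\alpha$ be an $\Imag\HQ$-valued $1$-form on a $4n$-manifold. Suppose that
each tangent space has a right quaternionic structure and a positive definite
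Hermitian form satisfying \eqref{curv}. Then $g=\Real\ip{\cdot,\cdot}$ is
quaternion K\"ahler, with connection form $\alpha$.
\end{proposition}
\begin{proof}
Let $\omega=2\Imag\ip{\cdot,\cdot}$. The Bianchi identity reads
$d\omega+\alpha\wedge\omega-\omega\wedge\alpha=0$, and this equation determines
$\alpha$ from $\omega$. It shows that the fundamental $4$-form is closed and
that the components of $\omega$ generate a differential ideal. For $n\ge2$
these conditions imply that $g$ is quaternion K\"ahler \cite{Sw1}. For every
$n$ the equation then identifies $\alpha$ with the Levi-Civita connection on
$\cV$, so \eqref{curv} fixes the scalar curvature. For $n=1$ it also says that
the tracefree Ricci tensor and one half of the Weyl tensor vanish.
\end{proof}

Since the scalar curvature is nonzero, $\cV$ is a simple ideal of the holonomy
algebra. Hence a given metric has only finitely many such bundles, and each is
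preserved by connected groups of isometries.

Let $\fa$ be an abelian Lie algebra acting by Killing fields $K_v$, $v\in\fa$.
The momentum map of $K_v$ is the unique section $\mu_v$ of $\cV$ with
\begin{equation}\label{mom}
D\mu_v(X)=2\Imag\ip{K_v,X}.
\end{equation}

\begin{definition}
A frame of $\cV$ is \emph{adapted}, with weight $\chi\in\fa^*$, if
$\mathcal L_{K_v}\alpha=\chi(v)[i,\alpha]$ for all $v\in\fa$. This holds when
each flow rotates the frame about its first axis at a constant rate.
\end{definition}

In an adapted frame, Cartan's formula and \eqref{curv} give
\begin{equation}\label{adapt}
\mu_v=\alpha(K_v)+\chi(v)i,\qquad d\mu_v(K_w)=\chi(w)[i,\mu_v].
\end{equation}
Therefore $D\mu_v(K_w)=[\mu_w,\mu_v]$, and by \eqref{mom} the form
\begin{equation}\label{G}
G(v,w):=\ip{K_v,K_w}+\mu_v\mu_w=g(K_v,K_w)-\mu_v\cdot\mu_w
\end{equation}
is real and symmetric.

We next compute the curvature of the ball bundle. Let $E$ be a right
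quaternionic Hilbert space, with product $\xi^\dagger\zeta$.

\begin{proposition}\label{ball}
Let $\alpha$ be an $\Imag\HQ$-valued $1$-form with curvature $F$, and let $q$
be a smooth $E$-valued function with $f=1-|q|^2>0$. Put $Dq=dq-q\alpha$ and
$\beta=q^\dagger Dq$. Then
\begin{equation*}
\hat\alpha=\frac{\alpha-\Imag(q^\dagger dq)}{f}=\alpha-\frac{\Imag\beta}{f}
\end{equation*}
has curvature
\begin{equation*}
\frac{F-Dq^\dagger\wedge Dq}{f}-\frac{\bar\beta\wedge\beta}{f^2}.
\end{equation*}
\end{proposition}
\begin{proof}
We have $d(Dq)=-Dq\wedge\alpha-qF$ and $\Real\beta=-\frac12df$. Hence
$\gamma=\Imag\beta$ satisfies
$d\gamma+\alpha\wedge\gamma+\gamma\wedge\alpha=Dq^\dagger\wedge Dq-|q|^2F$.
The curvature of $\alpha-\gamma/f$ is therefore
\begin{equation*}
F-\frac{Dq^\dagger\wedge Dq-|q|^2F}{f}
+\frac{df\wedge\gamma+\gamma\wedge\gamma}{f^2}.
\end{equation*}
The last numerator equals $-\bar\beta\wedge\beta$.
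\end{proof}

\begin{example}\label{hyp}
Take $\alpha=0$ and $q=x$ on the unit ball in $\HQ^n$. Then
$\hat\alpha=-\Imag(x^\dagger dx)/(1-|x|^2)$ is the connection form of the
metric $|dx|^2/f+|x^\dagger dx|^2/f^2$ of $\HH n$.
\end{example}

We say that metrics on open subsets $U_k\subset M$ \emph{converge} to a
complete metric on $M$ if every compact set eventually lies in $U_k$, and the
metrics converge smoothly on it. This implies smooth pointed convergence of
Riemannian manifolds, which is the topology used for paths below.

\section{The Multipole Quotients}

Let $(M,g)$ be a complete quaternion K\"ahler manifold with an abelian algebra
$\fa$ of Killing fields. Let $\nu$ be a finite positive measure on $\fa$ with
compact support, and set
\begin{equation*}
\phi=\int|\mu_v|\,d\nu(v),\qquad f=1-\phi,\qquad b=\int v\,d\nu(v)\in\fa.
\end{equation*}
The function $\phi$ is continuous and invariant under $\fa$.

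\begin{definition}
A connected component $U$ of $\{\phi<1\}$ is \emph{admissible} if it has an
adapted frame such that
\begin{enumerate}
\item $\mu_v(p)\notin(-\infty,0]\,i$ for all $p\in U$ and all $v$ in the
support of $\nu$;
\item $\chi(b)\ne1$.
\end{enumerate}
\end{definition}

On such a component the smooth functions
\begin{equation*}
q_v=\frac{|\mu_v|-i\mu_v}{\sqrt{2(|\mu_v|+\mu_v\cdot i)}}
\end{equation*}
satisfy $\bar q_viq_v=\mu_v$ and $|q_v|^2=|\mu_v|$. The formula for $q_v$
commutes with conjugation by $e^{it}$, so \eqref{adapt} gives
\begin{equation}\label{qK}
dq_v(K_w)=\chi(w)[i,q_v],\qquad Dq_v(K_w)=\chi(w)iq_v-q_v\mu_w.
\end{equation}
We regard $q=(q_v)$ as a map into $E=L^2(\nu,\HQ)$, with $|q|^2=\phi$.

\begin{theorem}\label{main}
If $U$ is admissible, then
\begin{equation}\label{anu}
\alpha_\nu=\frac1f\Bigl(\alpha-\int\Imag(\bar q_v\,dq_v)\,d\nu(v)\Bigr)
\end{equation}
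is the connection form of a complete quaternion K\"ahler metric $g_\nu$ on $U$,
invariant under $\fa$.
\end{theorem}

For $\nu=\sum_{j=1}^Nc_j\delta_{v_j}$ this is a quotient of the bundle of unit
balls in $\HQ^N$. The $j$th generator of $\R^N$ acts by $K_{v_j}$ on the base,
and rotates the $j$th coordinate at rate $1/c_j$. The momentum constraints are
$\bar q_jiq_j=\mu_{v_j}$. After unwinding the circles in their solution set,
the map $q$ is a global slice. We carry out the reduction one tangent space at
a time, which covers general measures as well.

\begin{proof}
Fix $p\in U$. Give $T_pM\oplus E$ the positive definite Hermitian form
\begin{equation*}
\iip{(X,\xi),(Y,\zeta)}=\frac{\ip{X,Y}+\xi^\dagger\zeta}{f}
+\frac{\overline{q^\dagger\xi}\;q^\dagger\zeta}{f^2},
\end{equation*}
and write $\hat X=(X,Dq(X))$. By Proposition~\ref{ball}, the curvature of
$\alpha_\nu$ takes the value $-2\Imag\iip{\hat X,\hat Y}$ on $X,Y$.

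\smallbreak\emph{The level set and the orbits.}
Define $\mathcal H\subset\mathcal N\subset T_pM\oplus E$ by
\begin{align*}
\mathcal N&=\{(X,\xi):\ \Imag(\bar q_vi\xi_v)=\Imag\ip{K_v,X}
\text{ for almost all }v\},\\
\mathcal H&=\{(X,\xi):\ \bar q_vi\xi_v=\ip{K_v,X}\text{ for almost all }v\}.
\end{align*}
The space $\mathcal H$ is the graph of a quaternionic linear map on $T_pM$, so
it is a quaternionic subspace of dimension $n$. Differentiating
$\bar q_viq_v=\mu_v$ gives $D\mu_v=2\Imag(\bar q_viDq_v)$. Hence
$\hat X\in\mathcal N$ by \eqref{mom}.

For a real function $\psi\in L^2(\nu)$ put
\begin{equation*}
w=\int\psi(v)\,v\,d\nu(v),\qquad Z_\psi=(K_w,\ \psi\,iq-q\mu_w).
\end{equation*}
Then $Z_\psi\in\mathcal N$ by \eqref{G}. Since
$q^\dagger(\psi\,iq-q\mu_w)=f\mu_w$, we find
\begin{equation}\label{key}
\iip{Z_\psi,(X,\xi)}
=\frac1f\int\psi(v)\bigl(\ip{K_v,X}-\bar q_vi\xi_v\bigr)\,d\nu(v).
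\end{equation}
This is real on $\mathcal N$ and zero on $\mathcal H$.

\smallbreak\emph{The horizontal lift.}
Let $\tau_v=\Real(\bar q_viDq_v)-g(K_v,\cdot)$. The vector $\hat X+Z_\psi$ lies
in $\mathcal H$ precisely when
\begin{equation}\label{psi}
\psi(v)\,|\mu_v|=\tau_v(X)-G(v,w).
\end{equation}
View $G$ as a map $\fa\to\fa^*$, and $W=\int v\otimes v\,|\mu_v|^{-1}d\nu$ as a
map $\fa^*\to\fa$. Solving \eqref{psi} is equivalent to solving
\begin{equation}\label{w}
(1+WG)w=\int\frac{\tau_v(X)}{|\mu_v|}\,v\,d\nu(v).
\end{equation}
We claim that $1+WG$ is invertible. If $w$ is in its kernel, put
$\psi=-G(\cdot,w)/|\mu_v|$. Then $w=\int\psi\,v\,d\nu$, and the
Cauchy--Schwarz inequality gives
\begin{equation*}
\int\psi^2|\mu_v|\,d\nu=-G(w,w)\le|\mu_w|^2\le\phi\int\psi^2|\mu_v|\,d\nu.
\end{equation*}
As $\phi<1$, we get $\psi=0$ and $w=0$. So each $X$ has a unique lift
$X^h=\hat X+Z_\psi\in\mathcal H$, and $w=w(X)$ is a smooth $\fa$-valued
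$1$-form on $U$.

Suppose that $X^h=0$. Then $X=-K_w$, and \eqref{qK} shows that $\psi$ is the
constant $\chi(w)$. Thus $w=\chi(w)b$. Since $\chi(b)\ne1$, this forces $w=0$
and $X=0$. Therefore $X\mapsto X^h$ is an isomorphism of $T_pM$ onto
$\mathcal H$.

By \eqref{key} we have $\Imag\iip{\hat X,\hat Y}=\Imag\iip{X^h,Y^h}$.
Proposition~\ref{crit} now shows that
\begin{equation}\label{gnu}
g_\nu(X,Y)=\Real\iip{X^h,Y^h}=\Real\iip{\hat X,Y^h}
\end{equation}
is quaternion K\"ahler with connection form $\alpha_\nu$. By \eqref{qK},
$\mathcal L_{K_w}\alpha_\nu=\chi(w)[i,\alpha_\nu]$, so $g_\nu$ is invariant
under $\fa$.

\smallbreak\emph{Completeness.}
Write $X^h=(X+K_{w(X)},\xi)$. Then $\Real(q^\dagger\xi)=-\frac12df(X)$, and
since $f\le1$ we have
\begin{equation*}
g_\nu(X,X)\ge|X+K_{w(X)}|_g^2+\tfrac14\bigl(d\log f(X)\bigr)^2.
\end{equation*}
Let $\gamma\colon[0,1)\to U$ be a curve of finite $g_\nu$-length. Put
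$a(t)=\exp\int_0^tw(\dot\gamma)$ and $\tilde\gamma(t)=a(t)\gamma(t)$. The
velocity of $\tilde\gamma$ is $a_*(\dot\gamma+K_{w(\dot\gamma)})$. So
$\tilde\gamma$ has finite $g$-length and converges to a point $p\in M$. The
inequality also bounds $f(\tilde\gamma)=f(\gamma)$ away from zero, so $p\in U$.

Choose $r>0$ such that the closed $g_\nu$-balls of radius $r$ about all points
near $p$ are compact. By invariance the same holds about $\gamma(t)$ for $t$
near $1$. The tail of $\gamma$ lies in one of these balls. Hence $g_\nu$ is
complete.
\end{proof}

The next formulae will let us recover $\nu$ from $g_\nu$.

\begin{proposition}\label{inv}
The momentum maps of $g_\nu$ are $\mu^\nu_u=(\mu_u-\chi(u)\mu_b)/f$. If
$\chi=0$, then the form \eqref{G} of $g_\nu$ is $G_\nu=f^{-1}G(1+WG)^{-1}$.
\end{proposition}
\begin{proof}
By \eqref{qK}, $q^\dagger Dq(K_u)=\chi(u)\mu_b-\phi\mu_u$. The first claim
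follows from \eqref{adapt}, applied to $\alpha_\nu$.

If $\chi=0$, then $\hat K_u=(K_u,-q\mu_u)$ and $\tau_v(K_u)=-G(v,u)$. By
\eqref{w}, the element $u'=u+w(K_u)$ equals $(1+WG)^{-1}u$. Thus
$K_u^h=(K_{u'},\xi)$ with $q^\dagger\xi=f\mu_{u'}-\mu_u$, and
\begin{equation*}
\iip{\hat K_u,K_u^h}
=\frac{\ip{K_u,K_{u'}}}{f}-\frac{\bar\mu_u\,q^\dagger\xi}{f^2}
=\frac{G(u,u')}{f}+\frac{|\mu_u|^2}{f^2}.
\end{equation*}
The second claim now follows from \eqref{gnu}.
\end{proof}

\section{The Symmetric Spaces}

Let $M$ be the noncompact dual of a Wolf space, with base point $o$ and Cartan
decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Here
$\mathfrak k=\mathfrak k_1\oplus\mathfrak{sp}(1)$ has the same rank as
$\mathfrak g$, which is at least two. Let $T$ be a maximal torus of the
isotropy group, and take $\fa$ to be its Lie algebra.

We use the frame of $\cV$ which is parallel along geodesics from $o$, with
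first axis fixed by $T$. It is adapted, and $2\chi$ is the root of
$\mathfrak{sp}(1)$. Let $e\in\fa\cap\mathfrak{sp}(1)$ satisfy $\chi(e)=1$. In
normal coordinates $y\in\HQ^n$, which are global, $K_e=-yi$. Equations
\eqref{curv} and \eqref{adapt} give
\begin{equation}\label{taylor}
\alpha=-\Imag(y^\dagger dy)+O(|y|^2),\qquad \mu_e=(1+|y|^2)\,i+O(|y|^3).
\end{equation}

\begin{proposition}\label{morse}
We have $\mu_e\cdot i\ge1$ on $M$. The function $|\mu_e|$ is proper, and its
only critical point is a nondegenerate minimum at $o$.
\end{proposition}
\begin{proof}
Transvections realize parallel transport. So for $Y\in\mathfrak p$, the value
of $\mu_e$ at $(\exp Y)o$ is the $\mathfrak{sp}(1)$ component of
$\exp(-\ad Y)e$, where $e$ is identified with $i$. Use the inner product on
$\mathfrak g$ given by the Killing form and the Cartan involution. Then
$\ad Y$ is symmetric, and $|[Y,e]|=|Y|$ because $\ad e$ is an orthogonal
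complex structure on $\mathfrak p$. Hence
\begin{equation*}
\mu_e\cdot i=\frac{(e,\cosh(\ad Y)e)}{|e|^2}\ge1+\frac{|Y|^2}{2|e|^2}.
\end{equation*}
By \eqref{mom}, the derivative of $|\mu_e|^2$ along the vector $K_e\mu_e$ is
$4|\mu_e|^2|K_e|^2$, which vanishes only at $o$. Nondegeneracy follows from
\eqref{taylor}.
\end{proof}

Fix a nonzero $e'\in\ker\chi$, and put $v_t=e+te'$. Let $\mathcal P_\delta$ be
the set of probability measures on $[-\delta,\delta]$ with mean zero. For
$0<\eps<1$ and $\sigma\in\mathcal P_\delta$, let $\nu$ be the image of
$\eps\sigma$ under $t\mapsto v_t$. Thus $b=\eps e$ and $\chi(b)=\eps$.

\begin{theorem}\label{sym}
For each $\eps\in(0,1)$ there is $\delta=\delta(\eps)>0$ with the following
properties.
\begin{enumerate}
\item Every $\sigma\in\mathcal P_\delta$ determines a complete quaternion
K\"ahler metric $g_{\eps,\sigma}$ on a neighbourhood of $o$ diffeomorphic to
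$\R^{4n}$.
\item As $\eps\to0$, these metrics converge to the symmetric metric, uniformly
in $\sigma$.
\item For fixed $\eps$, each isometry class contains $g_{\eps,\sigma}$ for at
most countably many $\sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $C$ be the compact set $\{|\mu_e|\le2/\eps\}$. If $\delta\le\eps$ is small
enough, then $\mu_{v_t}\cdot i\ge\frac12$ on $C$ for $|t|\le\delta$. Moreover
$\phi/\eps$ is then $C^2$-close to $|\mu_e|$ on $C$, uniformly in $\sigma$. So
$\phi>1$ on $\partial C$, and $\phi$ has a single critical point in $C$, a
nondegenerate minimum. Since $\phi(o)=\eps<1$, the set $U=C\cap\{\phi<1\}$ is
an admissible component and is diffeomorphic to $\R^{4n}$. Theorem~\ref{main}
gives (1). On a fixed compact set we have $\phi\to0$ and
$\alpha_\nu\to\alpha$ as $\eps\to0$, which gives (2).

For (3), we first show that $\sigma$ is determined by the quaternion K\"ahler
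manifold together with its $T$-action. Choose a weight $\lambda$ of $T$ on
$\mathfrak p$ with $\lambda(e')\ne0$, with the sign chosen so that
$\lambda(e)=1$. Let $T_\lambda$ be the subtorus with Lie algebra
$\ker\lambda$. Roots of $\mathfrak g$ are simple and are proportional only when
they are equal or opposite. Hence the fixed set of $T_\lambda$ is a surface
$\Sigma$ through $o$, and $T_\lambda$ rotates the frame nontrivially.

It follows that on $\Sigma$ every $\mu_v$ is a multiple of $i$, and that
$\mu_v=\chi(v)i$ when $\lambda(v)=0$. Therefore
\begin{equation*}
\mu_v=(\chi(v)+s\lambda(v))\,i,\qquad s=|\mu_e|-1,\qquad f=1-\eps(1+s).
\end{equation*}
By Proposition~\ref{morse}, $s$ is a radial coordinate on $\Sigma$. By
Proposition~\ref{inv}, $|\mu^\nu_{e'}|=|\lambda(e')|\,s/f$. This is an
increasing function of $s$ which does not involve $\sigma$. So $\Sigma\cap U$
and the function $s$ on it are determined by $g_\nu$, its quaternionic
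structure and the action.

Let $X$ be the radial field on $\Sigma\smallsetminus\{o\}$ with $ds(X)=1$, and
put $\ell(t)=\lambda(v_t)$. Then $\alpha(X)=0$ and $g(K_v,X)=0$. The functions
$q_{v_t}=\sqrt{1+s\ell(t)}$ are real on $\Sigma$, so $Dq(X)$ is real. Hence
$\tau_v(X)=0$ and $X^h=\hat X$. By \eqref{qK}, $Dq(K_u)$ is imaginary on
$\Sigma$, so $X$ is $g_\nu$-orthogonal to the orbits of $T$. On the surface
$\Sigma\cap U$ we thus have
\begin{equation*}
|ds|^{-2}=g_\nu(X,X)=\frac1f\Bigl(g(X,X)
+\frac\eps4\int\frac{\ell^2}{1+s\ell}\,d\sigma\Bigr)+\frac{\eps^2}{4f^2}.
\end{equation*}
Here $g(X,X)$ is a fixed function of $s$, so the integral is determined for
small $s>0$. Its Taylor coefficients give $\int\ell^k\,d\sigma$ for $k\ge2$,
and the moments with $k=0,1$ equal one. As $\ell$ is a nonconstant affine
function, these moments determine $\sigma$.

Now fix $\sigma$. An isometry from $g_{\eps,\sigma'}$ to $g_{\eps,\sigma}$
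yields a homomorphism from $T$ to the identity component of the isometry group
of $g_{\eps,\sigma}$. It also yields one of the finitely many quaternionic
structures of that metric. The homomorphism can be conjugated into a fixed
maximal compact torus, so there are only countably many conjugacy classes of
them. By the above, the class and the quaternionic structure together determine
$\sigma'$. This proves (3).
\end{proof}

There are only finitely many symmetric quaternion K\"ahler spaces in each
dimension. So for $n\ge2$ and fixed $\eps$, Berger's theorem shows that all but
countably many of these metrics have holonomy equal to $Sp(n)Sp(1)$.

We now let the mass of a single pole grow.

\begin{theorem}\label{path}
For $0<\eps<1$, the measures $\eps\delta_e$ give a path of complete quaternion
K\"ahler manifolds diffeomorphic to $\R^{4n}$. It converges to $M$ as
$\eps\to0$, and to $\HH n$ as $\eps\to1$.
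\end{theorem}
\begin{proof}
By Proposition~\ref{morse}, the set $\{|\mu_e|<1/\eps\}$ is an admissible open
ball. The form \eqref{anu} depends smoothly on $\eps$ and equals $\alpha$ at
$\eps=0$.

For the other limit put $\eps=1-r^2$ and $y=rx$. By \eqref{taylor},
$q_e=1+\frac12|y|^2+O(|y|^3)$. In the coordinate $x$ we therefore have
\begin{gather*}
\alpha=-r^2\Imag(x^\dagger dx)+O(r^3),\qquad \Imag(\bar q_e\,dq_e)=O(r^3),\\
f=r^2(1-|x|^2)+O(r^3),
\end{gather*}
with all derivatives, uniformly on compact sets. Every compact subset of
$\{|x|<1\}$ thus lies in the domain of the metric for small $r$. On it
$\alpha_\nu$ converges smoothly to $-\Imag(x^\dagger dx)/(1-|x|^2)$. By
Example~\ref{hyp} the metrics converge to that of $\HH n$.
\end{proof}

Contracting the support of $\sigma$ to $0$ joins each metric of
Theorem~\ref{sym} to this path.

\section{The Alekseevsky Spaces}

In this section $M$ is any homogeneous quaternion K\"ahler manifold other than
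$\HH n$. We replace the torus by a pair of nilpotent generators.

We use the following structure theory \cite{BL,Al,Co}. A completely solvable
group $S$ acts simply transitively on $M$ by isometries. Its Lie algebra
contains a Heisenberg ideal $\mathfrak h$ of dimension $2n+1$, with centre
$\R z$. It also contains an element $\Delta$ which acts by $2$ on $z$ and by
$1$ on $\mathfrak h/\R z$.

By complete solvability there is $z'\in\mathfrak h$ such that
$\fa=\R z\oplus\R z'$ is a two dimensional ideal, and it is abelian. Put
$v_t=z'+tz$. The group $\Ad(S)|_\fa$ lies in the group $B$ of triangular
matrices with positive diagonal. It contains the unipotent maps
$v_t\mapsto v_{t+\eta}$, which come from $\mathfrak h$.

Let $m(u,v)=\mu_u\cdot\mu_v$. Both $m$ and $G$ are equivariant: for $s\in S$,
their values at $sp$ are the pullbacks of their values at $p$ by $\Ad_{s^{-1}}$.

\begin{proposition}\label{nondeg}
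At every point, $m$ is positive definite and $G\ne0$.
\end{proposition}
\begin{proof}
By equivariance $m$ has constant rank. Suppose that $\mu_u(p)=0$ with $u\ne0$.
Since $K_u(p)\ne0$, equation \eqref{mom} shows that $D\mu_u$ has rank three at
$p$. But $m$ has rank at most one, so near $p$ the section $\mu_u$ is either
zero or a functional multiple of a nonvanishing section. Then $D\mu_u$ has rank
at most one at $p$, a contradiction.

If $G$ vanishes at one point, it vanishes everywhere. Then \eqref{G} gives
$\ip{K_u,K_v}=\bar\mu_u\mu_v$. So $K_v=\xi\mu_v$ for all $v$, where
$\xi=K_z\mu_z^{-1}$. By \eqref{mom}, $d\log|\mu_v|=-2g(\xi,\cdot)$ is
independent of $v\ne0$. Thus $m$ is constant up to scale, which the unipotent
maps rule out.
\end{proof}

The group $B$ acts simply transitively on inner products on $\fa$. Hence
$G=\Gamma(m)$ for a smooth $B$-equivariant function $\Gamma$, and $\Gamma$ is
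homogeneous of degree one.

Orthonormalizing $\mu_z,\mu_{z'}$ gives a global frame of $\cV$ which is
invariant under $\fa$. It is adapted with $\chi=0$, and no $\mu_{v_t}$ is a
multiple of $i$. So for every measure with compact support on the line
$\{v_t\}$, all components of $\{\phi<1\}$ are admissible.

\begin{theorem}\label{alek}
Fix distinct real numbers $t_1,\dots,t_N$. For $c\in(0,\infty)^N$, let
$\nu=\sum c_j\delta_{v_{t_j}}$.
\begin{enumerate}
\item The set $U_c=\{\phi<1\}$ is diffeomorphic to $\R^{4n}$ and carries a
complete quaternion K\"ahler metric $g_c$.
\item The metric $g_c$ depends continuously on $c$, and converges to the
homogeneous metric as $c\to0$.
\item For each $c$, the set of $c'$ such that $g_{c'}$ is isometric to $g_c$
has Hausdorff dimension at most $4n(4n+1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $o\in M$. After conjugating $\Delta$ by an element of $\exp\mathfrak h$, we
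may assume that its eigenvectors in $\fa$ are orthogonal for $m_o$. Along each
curve $r\mapsto s\exp(r\Delta)o$, every $|\mu_v|$ with $v\ne0$ then decreases
from $\infty$ to $0$ with negative derivative. The same is true of $\phi$. So
$\{\phi=1\}$ is a cross-section of this flow, and $U_c$ is diffeomorphic to
$M$. Statements (1) and (2) now follow from Theorem~\ref{main} and
\eqref{anu}.

For (3) we derive linear equations for $c$. For an inner product $h$ on $\fa$
and $d\in\R^N$, define an endomorphism of $\fa$ by
\begin{equation*}
L_d(h)=\sum_jd_j\Bigl(|v_{t_j}|_h\,\mathrm{id}
+\frac{v_{t_j}\otimes\Gamma(h)v_{t_j}}{|v_{t_j}|_h}\Bigr).
\end{equation*}
By Proposition~\ref{inv}, the momentum maps of $g_c$ have Gram matrix
$h=m/f^2$. Homogeneity gives $G=f^2\Gamma(h)$ and $1+L_c(h)=(1+WG)/f$. The
formula for $G_\nu$ therefore becomes
\begin{equation}\label{lin}
G_\nu\bigl(1+L_c(h)\bigr)=\Gamma(h).
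\end{equation}
Both $h$ and $G_\nu$ are computed from $g_c$, its quaternionic structure and
the two Killing fields.

We claim that the equations \eqref{lin}, taken at all points of $U_c$, have $c$
as their only solution. Let $d$ be the difference of two solutions, so that
$G_\nu L_d(h)=0$. Since $G_\nu=f^{-1}(1+GW)^{-1}G$, homogeneity gives
$G\,L_d(m)=0$ on $U_c$. Fix $p\in U_c$ and move it a short distance by a one
parameter subgroup of $\exp\mathfrak h$ inducing $v_t\mapsto v_{t+\eta}$. By
equivariance, for all small $\eta$,
\begin{equation*}
\sum_jd_jR(t_j+\eta)=0,\qquad
R(t)=\frac{m_p(v_t,v_t)\,G_p+G_pv_t\otimes G_pv_t}{\sqrt{m_p(v_t,v_t)}}.
\end{equation*}
The quadratic $m_p(v_t,v_t)$ has two nonreal roots $t_\pm$, with
$\Imag t_+>0$. The vectors $v_{t_\pm}$ are conjugate and span the
complexification of $\fa$. As $G_p$ is real and nonzero, $G_pv_{t_+}\ne0$.
Thus $R$ is holomorphic on the strip $|\Imag t|<\Imag t_+$, and $t_+$ is the
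only point of the upper edge near which it is unbounded. Distinct real
translates of $R$ are therefore linearly independent. So $d=0$, proving the
claim.

Now fix $c$, and let $\mathfrak i$ be the space of Killing fields of $g_c$. Its
dimension is at most $2n(4n+1)$. Suppose that $g_{c'}$ is isometric to $g_c$.
Transporting $K_z$, $K_{z'}$ and the quaternionic structure of $g_{c'}$ to
$U_c$ gives a pair $k\in\mathfrak i^2$ and one of finitely many quaternionic
structures. By the claim, $c'$ is the unique solution of the equations
\eqref{lin} formed from these data.

Finitely many points of a fixed countable dense subset of $U_c$ already give a
subsystem of $N$ independent equations. Its coefficients are smooth in $k$, so
its solution is a smooth function on an open subset of $\mathfrak i^2$. There
are only countably many such subsystems. Hence all the $c'$ lie in a countable
union of smooth images of open subsets of $\mathfrak i^2$, which proves (3).
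\end{proof}

Theorems~\ref{sym} and~\ref{alek} together cover all the homogeneous spaces.
Combining Theorem~\ref{path} with known deformations of cubic forms, we can
also connect them.

\begin{corollary}\label{conn}
Every homogeneous quaternion K\"ahler manifold of dimension $4n$ and negative
scalar curvature is joined to $\HH n$ by a path of complete quaternion K\"ahler
manifolds diffeomorphic to $\R^{4n}$.
\end{corollary}
\begin{proof}
The symmetric case is Theorem~\ref{path}. For the others we use the q-map. It
assigns a complete quaternion K\"ahler metric on $\R^{4n}$ to each closed
connected projective special real manifold of dimension $n-2$ \cite{CHM,CNS}.
The metric is an explicit rational expression in the defining cubic form.
Every non-symmetric Alekseevsky space arises in this way, as does
$SO_0(4,n)/SO(4)\times SO(n)$ for $n\ge3$ \cite{dWVP,Co}.

By a theorem of D.~Lindemann \cite{Li}, these special real manifolds are, up to
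linear equivalence, exactly the components through $(1,0)$ of the hypersurfaces
\begin{equation*}
x^3-x|y|^2+P(y)=1,\qquad \max_{|y|=1}P(y)\le\frac2{3\sqrt3},
\end{equation*}
where $P$ is a cubic form on $\R^{n-2}$. The condition on $P$ is convex. So a
segment of cubics joins the given space to $SO_0(4,n)/SO(4)\times SO(n)$, and
Theorem~\ref{path} completes the path.
\end{proof}

\section{Quotients and hyperbolic eigenfunctions}

We finish by comparing our formulae with those of \cite{BCGP}. In the setting
of the previous section, put $\Phi=(\det m)^{-1/4}$, and define half-space
coordinates by
\begin{equation*}
\frac{m}{\sqrt{\det m}}=
\begin{pmatrix}1/\rho&\eta/\rho\\ \eta/\rho&(\rho^2+\eta^2)/\rho\end{pmatrix}
\end{equation*}
in the basis $z,z'$. Passing from $g$ to $g_\nu$ replaces $m$ by $m/f^2$. This
leaves $\rho$ and $\eta$ unchanged, and replaces $\Phi$ by
\begin{equation*}
\Phi_\nu=f\Phi=\Phi-\int\frac{\sqrt{\rho^2+(\eta+t)^2}}{\sqrt\rho}\,d\nu(t).
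\end{equation*}
In dimension four, $\Phi$ is a constant multiple of the eigenfunction of
Calderbank and Pedersen \cite{CP}. The integrand is the monopole solution which
\cite{BCGP} associates with one coordinate of the ball. In higher dimensions
$\Phi$ depends on further variables and need not determine the metric.
Theorem~\ref{main} shows that monopoles can still be subtracted from it, and
that the region where $\Phi_\nu$ stays positive is again complete.

\end{document}
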